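\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\mf}{\mathfrak}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Moments of $L$-functions of super-even characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of an odd prime $p$. The super-even characters of $\bF_q[T]$ are the
analogues of the Hecke characters that measure angles of Gaussian integers. Their
$L$-functions form a symplectic family, and their twists by the quadratic character
modulo $T$ form an orthogonal family. For every $k$ and every fixed
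$q\ge(8k+9)^{1200k^3}$, we prove the Conrey--Farmer--Keating--Rubinstein--Snaith
conjecture for the shifted $k$-th moment of both families, with a power-saving error
term. We also prove it for the Artin--Schreier $L$-functions of odd polynomials. The
main ingredient is a cohomological vanishing theorem for the wildly ramified sheaves
attached to these families.
\end{abstract}
\maketitle

\section{Introduction}
Hecke proved that the angles of Gaussian primes are equidistributed by means of the
$L$-functions of the characters $\alpha\mapsto(\alpha/|\alpha|)^{4m}$. For these and
other families, Keating and Snaith \cite{KS} and Conrey, Farmer, Keating, Rubinstein and
Snaith \cite{CFKRS} have given a procedure which predicts all integral moments at the
central point. Over number fields only low moments are accessible; see \cite{Ji} for
recent work on the second moment of Hecke's family.

The counterparts of Hecke's characters over $\bF_q[T]$ are the super-even characters of
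Rudnick and Waxman \cite{RW}. Katz \cite{Ka17} showed that, as $q\to\infty$, their
Frobenius classes equidistribute in a symplectic group, and those of their quadratic
twists in an orthogonal group. This determines the moments when the conductor is fixed
and $q$ grows. The analogue of the classical problem is the opposite limit, with $q$ fixed.

In that limit, Sawin \cite{Sa} deduced the moment conjecture for the unitary family of
all even characters modulo $T^{n+1}$ from a hypothesis on the vanishing of cohomology.
He proposed Katz's two families as the natural symplectic and orthogonal cases, where a
similar hypothesis would be needed. The super-even characters of order $p$ give the
Artin--Schreier $L$-functions of odd polynomials, whose zeros were studied by Entin
\cite{En} and by Entin and Pirani \cite{EP}. For the unitary family of all polynomials,
Florea, Jones and Lal\'{\i}n \cite{FJL} computed the second absolute moment, and the
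moments without absolute values in a range limited by $p$ and $q$. For quadratic
characters, all moments are known for large odd $q$ by work of Bergstr\"om, Diaconu,
Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams
\cite{MPPRW}. That family is tamely ramified, and the proof passes to characteristic
zero and to braid groups.

The purpose of this paper is to obtain all moments of Katz's two families and of the odd
Artin--Schreier family (Theorem \ref{main} and Corollary \ref{central}). As in
\cite{MPPRW}, $q$ is fixed but must be large in terms of the order of the moment. We use
Sawin's decomposition of a moment into irreducible characters, and prove the required
vanishing directly in characteristic $p$ (Theorem \ref{vanishing}). To do so we stratify
the space of characters by conductor and estimate local cohomology along the imprimitive
strata by the Fourier transform. The final induction on cohomological degree is modelled
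on that of \cite{MPPRW}.

\section{Statement of results}
\subsection{Super-even characters}
Let $q$ be a power of an odd prime $p$, let $g\ge1$, and put $n=2g+1$. A Dirichlet
character of $\bF_q[T]$ modulo $T^{n+1}$ is \emph{super-even} if it is trivial on the
even polynomials prime to $T$. These characters form a group of order $q^{g+1}$, whose
imprimitive members are the super-even characters modulo $T^{n-1}$. Let $\mc S_g$ be the
set of primitive members. When $p\nmid n$, let $\mc A_g\subset\mc S_g$ consist of those
of order $p$. They correspond to the curves $y^p-y=f(x)$ with $f$ odd of degree $n$
\cite[\S8]{En}. We write $\mc F_g$ for either family.

\subsection{$L$-functions}
For monic $f\in\bF_q[x]$ put $f^*(T)=T^{\deg f}f(1/T)$. Let $\chi_2$ be the quadratic
character of $\bF_q$, with $\chi_2(0)=0$. Fix $\kappa\in\{0,1\}$ and put $N=2g+\kappa$.
If $\kappa=0$, let $\omega(f)=1$ and $\tau=\sqrt q$. If $\kappa=1$, let
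$\omega(f)=\chi_2((-1)^{\deg f}f(0))$ and fix $\tau$ with $\tau^2=\chi_2(-1)q$. For
$\chi\in\mc S_g$ we have \cite{Ka17}
\[
\mc L(u,\chi):=\sum_{f\text{ monic}}\omega(f)\chi(f^*)(u/\tau)^{\deg f}
=\det(1-u\Theta_\chi),
\]
where $\Theta_\chi\in USp(N)$ if $\kappa=0$ and $\Theta_\chi\in O(N)$ if $\kappa=1$. The
Dirichlet $L$-function of $\chi$ is $(1-q^{-s})\mc L(q^{1/2-s},\chi)$ with $\kappa=0$.
That of its twist by the quadratic character modulo $T$ is
$\mc L(\chi_2(-1)\tau q^{-s},\chi)$ with $\kappa=1$.

\subsection{Main results}
Call $f$ \emph{diagonal} for $\mc S_g$ if $f^*(T)=f^*(-T)$, and diagonal for $\mc A_g$ if
$f^*(T)/f^*(-T)$ is a $p$-th power. Let $k\ge1$ and
$I=\{(i,j):1\le i\le j-\kappa,\ j\le k\}$. For $u=(u_1,\dots,u_k)$ put
\[
Z(u)=\sum_{\substack{f_1,\dots,f_k\text{ monic}\\ f_1\cdots f_k\text{ diagonal}}}
\ \prod_{i=1}^k\omega(f_i)(u_i/\tau)^{\deg f_i},
\qquad D(u)=\prod_{(i,j)\in I}(1-u_iu_j).
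\]
By Lemma \ref{euler}, $A=DZ$ is holomorphic for $|u_i|<q^{1/6}$. For
$J\subset\{1,\dots,k\}$, let $u^J$ be obtained from $u$ by inverting the $u_i$ with $i\in J$.

\begin{thm}\label{main}
Fix $k\ge1$ and an odd prime power $q\ge(8k+9)^{1200k^3}$. Let $\mc F_g$ be $\mc S_g$ or
$\mc A_g$, and let $\kappa\in\{0,1\}$. Uniformly for $|u_1|=\dots=|u_k|=1$, we have
\[
\frac1{\#\mc F_g}\sum_{\chi\in\mc F_g}\prod_{i=1}^k\mc L(u_i,\chi)
=\sum_J Z(u^J)\prod_{i\in J}u_i^N+O_{q,k}\big(q^{-g/(400k^2)}\big).
\]
Here $J$ runs over all subsets of $\{1,\dots,k\}$ if $\kappa=0$, and over those of even
size if $\kappa=1$. At poles of the individual terms, the sum is defined by continuity.
\end{thm}

The main term is the one given by the recipe of \cite[\S4]{CFKRS}.

\begin{cor}\label{central}
Under the same assumptions,
\[
\frac1{\#\mc F_g}\sum_{\chi\in\mc F_g}\mc L(1,\chi)^k
=Q_k(N)+O_{q,k}\big(q^{-g/(400k^2)}\big).
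\]
Here $Q_k$ is a polynomial of degree $k(k+1)/2$ if $\kappa=0$ and of degree $k(k-1)/2$ if
$\kappa=1$. Its leading coefficient is
$A(1,\dots,1)\prod_{(i,j)\in I}(i+j-2\kappa)^{-1}>0$.
\end{cor}

\section{Preliminaries}
\subsection{Two expansions}
Let $\mu$ denote a partition with at most $k$ parts, and let $s_\mu$ be its Schur
polynomial. Put $\Delta(u)=\prod_{i<j}(u_i-u_j)$.

\begin{lem}\label{euler}
The function $A$ is holomorphic for $|u_i|<q^{1/6}$, and $A(1,\dots,1)>0$. We have
$A=\sum_\mu A_\mu s_\mu$ with $A_\mu\ll q^{-|\mu|/8}$.
\end{lem}
\begin{proof}
For a prime $P$ put $P^\iota(x)=(-1)^{\deg P}P(-x)$. A polynomial is diagonal exactly when
its valuations at each $P$ and $P^\iota$ are equal (for $\mc A_g$, congruent modulo $p$).
Hence $Z$ is an Euler product over the orbits $\{P,P^\iota\}$, that is, over the primes
$R$ of the polynomial ring in $x^2$. Apart from the prime below $x$, the character
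$\eta(R)=\chi_2((-1)^{\deg R}R(0))$ equals $1$ if $R$ splits and $-1$ if $R$ is inert.
With $y_i=(u_i/\sqrt q)^{\deg R}$, the factor at $R$ is
\[
1+\eta(R)^\kappa\sum_{i\le j}y_iy_j+\eta(R)^{1-\kappa}\sum_{i<j}y_iy_j+O(\max|y_i|^3).
\]
We have $\prod_R(1-t^{\deg R})=1-qt$ and $\prod_R(1-\eta(R)t^{\deg R})=1$. Thus $A$ is a
product of factors $1+O(\max|y_i|^3)$, which converges absolutely for $|u_i|<q^{1/6}$.

At $u=(1,\dots,1)$, a split factor of $Z$ is a mean of $|1-\theta|^{-2k}$ over numbers
with $|\theta|<1$. Every other factor is $(1-\theta)^{-k}$ with $-1<\theta<1$. This gives
positivity. Cauchy's estimate for $\Delta A$ gives the bound on $A_\mu$.
\end{proof}

Let $\sigma=\pm1$, with $\sigma=1$ if $\kappa=0$, and define
\[
R_\mu(u;\sigma)=\sum_{J\subset\{1,\dots,k\}}\frac{s_\mu(u^J)}{D(u^J)}
\prod_{i\in J}\sigma u_i^N.
\]
With $l_j=\mu_j+k-j$ and $N'=N+2k-2\kappa$, this says that
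\begin{equation}\label{alt}
D\Delta R_\mu=\det\big(u_i^{l_j}-(-1)^\kappa\sigma u_i^{N'-l_j}\big).
\end{equation}
By Weyl's character formula, $R_\mu$ is $(u_1\cdots u_k)^{N/2}$ times a signed sum of at
most two irreducible characters of $Sp(2k)$ or $Spin(2k)$. The dimension formula gives
\begin{equation}\label{Rbound}
R_\mu(u;\sigma)\ll_k(g+|\mu|)^{k^2}\qquad(|u_i|=1).
\end{equation}
For $\mu_1\le g$, let $W_\mu$ be the irreducible representation of $Sp(N)$ or $O(N)$ on
traceless tensors whose Young diagram has columns of lengths $\mu_1,\dots,\mu_k$. The
next identity is classical; compare \cite{BG} and \cite{Sa}.

\begin{lem}\label{expansion}
Let $\Theta$ lie in $USp(N)$ if $\kappa=0$ and in $O(N)$ if $\kappa=1$. Then
\[
\prod_{i=1}^k\det(1-u_i\Theta)=\sum_{\mu_1\le g}c_\mu(\Theta)R_\mu(u;\det(-\Theta)).
\]
Here $c_\mu(\Theta)$ is the coefficient of $s_\mu$ in $D(u)\prod_i\det(1-u_i\Theta)$, and
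$c_\mu(\Theta)=\tr(-\Theta\mid W_\mu)$.
\end{lem}
\begin{proof}
Multiply the left side by $D\Delta$, and put $\sigma=\det(-\Theta)$. The result is
alternating and has degree at most $N'$ in each variable. It is reciprocal in each
variable with sign $-(-1)^\kappa\sigma$. It is therefore a combination of the
determinants \eqref{alt} with $l_1<N'/2$, that is, with $\mu_1\le g$. The coefficient of
such a determinant is the coefficient of $\prod u_i^{l_i}$. With
$e_j=\tr\wedge^j(-\Theta)$, Weyl's denominator formula shows that it equals
\[
\det(e_{\mu_i-i+j}-e_{\mu_i-i-j})\quad(\kappa=0),\qquad
\tfrac12\det(e_{\mu_i-i+j}+e_{\mu_i-i-j+2})\quad(\kappa=1).
\]
These are the determinantal formulas for the character of $W_\mu$ \cite[\S24.2]{FH}.
\end{proof}

\subsection{Width and depth}
Let $V$ carry a nondegenerate form, alternating if $\kappa=0$ and symmetric if
$\kappa=1$. Write $G(V)$ for its isometry group and $G^0(V)$ for the identity component.
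An irreducible representation $W$ of $G(V)$ has \emph{width at most $k$} if all
coordinates of its weights lie in $[-k,k]$. Its \emph{depth} is the least codimension of
a nondegenerate subspace $V'$ such that $G^0(V')$ fixes a nonzero vector of $W$.
\begin{enumerate}
\item[(R1)] Suppose that $V=V_1\perp V_2$, that $W$ has width at most $k$, and that
$U\otimes U'$ is an irreducible constituent of $W$ under $G(V_1)\times G(V_2)$. Then $U$
and $U'$ have width at most $k$, and $\dep W\le\dep U+\dim V_2$.
\item[(R2)] Suppose that $W$ has width at most $k$ and depth $s<\frac12\dim V$. Then its
highest weight has at most $s$ nonzero entries, and $W$ is a summand of
$V^{\otimes a}\otimes\det^j$ for some $a\le ks$ and $j\in\{0,1\}$.
\end{enumerate}
The first statement is immediate. The second follows from the classical branching rules,
by which the number of rows of a Young diagram drops by at most the codimension. It
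implies that $\dep W_\mu\ge\mu_1$.

\subsection{The universal sheaves}
Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Cohomology
is taken over $\overline{\bF}_q$. We recall the construction of \cite{Ka17} in convenient
coordinates.

Let $X_n$ be the affine space with coordinates $a_j$, where $j\le n$ is odd. Write
$j=p^{v(j)}j'$ with $p\nmid j'$, and fix $\nu$ with $p^\nu>n$. Consider the Witt vector of
length $\nu$
\begin{equation}\label{witt}
\xi(a)=\sum_j\mathsf V^{\nu-1-v(j)}[a_jx^{j'}],
\end{equation}
where $\mathsf V$ is the Verschiebung and the brackets denote Teichm\"uller lifts.
Together with a faithful character of $\mathbb Z/p^\nu$, it defines an
Artin--Schreier--Witt sheaf $\ms L$ on $X_n\times\A^1$. The Swan conductor of
$\ms L_a\otimes\ms L_{a'}^{-1}$ at $\infty$ is the largest $j$ with $a_j\ne a_j'$. Class
field theory identifies $X_n(\bF_q)$ with the super-even characters modulo $T^{n+1}$,
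where $T=1/x$, and similarly over every finite extension. The primitive characters
correspond to $X_n^\circ=\{a_n\ne0\}$.

The characters of order dividing $p$ correspond to the subspace $Y_n$ on which $a_j=0$
for $p\mid j$. We identify its points with the polynomials $f=\sum a_jx^j$, so that
$\ms L$ restricts to the Artin--Schreier sheaf $\ms L_{\psi(f)}$. Call $m\ge1$
\emph{admissible} if $(m,2p)=1$. Then $Y_n$ is stratified by the origin $Y_0^\circ$ and
the sets $Y_m^\circ$ of polynomials of admissible degree $m$. Let $i_m$ be the inclusion
of $Y_m^\circ$, and let $B_m\subset Y_m^\circ$ consist of the monic polynomials. Put
$\delta(m)=\dim Y_m$. Consecutive admissible numbers differ by at most $4$, so
\begin{equation}\label{delta}
\delta(e)-\delta(m)\ge(e-m)/4\qquad(e>m,\text{ each admissible or }0).
\end{equation}

If $\kappa=0$, put $C=\A^1$ and $\ms F=\ms L$. If $\kappa=1$, put $C=\Gm$ and
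$\ms F=\ms L\otimes\ms L_{\chi_2(x)}$. Let $\pi:X_n\times C\to X_n$ be the projection, and
let $V$ be $R^1\pi_!\ms F$ with Frobenius divided by $\tau$. On the locus of Swan
conductor $m\ge1$, the other $R^i\pi_!\ms F$ vanish, and $V$ is lisse of rank
$m-1+\kappa$ and pure of weight $0$. Cup product and $x\mapsto-x$ give $V$ a form which
is nondegenerate on every stalk. It is alternating if $\kappa=0$ and symmetric if
$\kappa=1$. The Frobenius class at $\chi$ is $\Theta_\chi$. A representation $W$ of
$G(V)$ defines a lisse sheaf on this locus, which we denote by $W(V)$ or simply $W$.

Let $s\in\Gm$ act by $a_j\mapsto s^{2j'}a_j$. The substitution $x\mapsto s^2x$ shows that
$V$ is equivariant. The action map $\Gm\times B_m\to Y_m^\circ$ is the \'etale cover
$s^{2m}=a_m$. For an equivariant sheaf $\ms H$ on $Y_m^\circ$ we therefore have
\begin{equation}\label{kummer}
H^*(\Gm)\otimes H^*(B_m,\ms H)=\bigoplus_{\rho^{2m}=1}H^*(Y_m^\circ,\ms H\otimes\ms L_\rho),
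\end{equation}
where $\ms L_\rho$ is the Kummer sheaf in the variable $a_m$. These $\ms L_\rho$ are
equivariant too.

We shall use three standard facts.
\begin{enumerate}
\item[(F1)] If $j$ is an affine immersion of a smooth variety of dimension $e$ and
$\ms H$ is lisse, then $j_!\ms H[e]$ and $Rj_*\ms H[e]$ are perverse. For an immersion
$i$, the functor $i^!$ preserves ${}^pD^{\ge0}$. Restriction to the zero set of one
function sends ${}^pD^{\ge0}$ to ${}^pD^{\ge-1}$. On a variety of dimension $e$ one has
${}^pD^{\ge0}\subset D^{\ge-e}$. See \cite[\S\S2.2, 4.1]{BBD}.
\item[(F2)] If $\Gm$ acts linearly on an affine space with positive weights, the
cohomology of an equivariant complex equals its stalk at the origin \cite{Sp,Br}.
\item[(F3)] The $\ell$-adic Fourier transforms defined with and without compact supports
agree \cite[1.3.1.1]{La}.
\end{enumerate}

\subsection{Some auxiliary lemmas}

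\begin{lem}\label{special}
Let $\pi$ be a smooth affine curve with geometrically connected fibres over a henselian
local base, and let $\ms E$ be a lisse sheaf on it. Suppose that $H^1_c\to H^1$ is
bijective on the geometric closed fibre. Then the lisse sheaf defined by this cohomology
group is a direct summand of $R^1\pi_!\ms E$.
\end{lem}
\begin{proof}
Specialization maps this lisse sheaf to $R^1\pi_!\ms E$, and the same holds for
$\ms E^\vee$. The cup product restricts to the pairing on the closed fibre, which is
perfect. This provides a retraction.
\end{proof}

Let $S$ be $X_n$, or $Y_n$ with $n$ admissible, and let $j:S^\circ\to S$ be the inclusion
of $\{a_n\ne0\}$. On the henselization of $S$ at a point $y\in Y_m^\circ$ with $m\ge1$,
Lemma \ref{special} gives
\[
V=V_y\perp\Phi_y.
\]
Here $V_y$ is geometrically constant, and $\Phi_y$ has rank $n-m$ over $S^\circ$.

\begin{lem}\label{homog}
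Let $E\supset\bF_q$ be a perfect field, let $y\in B_m(E)$, and put $y_0=x^m$. There is an
automorphism $\gamma_*$ of the perfection of $S_E$ with the following properties. It sends
$y_0$ to $y$ and preserves $S^\circ$ and the strata of $Y_n$. It fixes the function $a_n$
if $S=Y_n$. Finally, $\Phi_y$ pulls back isometrically to $\Phi_{y_0}$ on the part of the
henselization lying over $S^\circ$.
\end{lem}
\begin{proof}
Put $z=1/x$. Since $p\nmid m$, there is an odd polynomial $\gamma(z)=z\,u(z)$ over $E$
with $u(0)=1$ and $\gamma(z)^{-m}\equiv y\bmod zE[[z]]$.

Let $R$ be a perfect $E$-algebra. Modulo $W_\nu(R[[z]])+(\mathsf F-1)W_\nu(R[1/z])$, every
element of $W_\nu(R((z)))$ is congruent to a unique finite sum of the shape \eqref{witt},
where $j$ now runs over all positive integers with $v(j)<\nu$. Existence follows by
removing $p$-th powers from one Witt component at a time. Uniqueness follows from the
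formula for the Swan conductor.

The substitution $z\mapsto\gamma(z)$ permutes these classes, functorially in $R$. It is
additive, preserves Swan conductors and commutes with $z\mapsto-z$. It therefore induces
an automorphism $\gamma_*$ with the first two properties.

For $a\in S(R)$, the vectors $\xi(a)\circ\gamma$ and $\xi(\gamma_*a)$ differ by an element
of $W_\nu(R[z,1/u])+(\mathsf F-1)W_\nu(R[1/z])$. Hence, on the henselization of
$S\times\mathbb P^1$ at $(y_0,\infty)$, the pullbacks of $\ms F$ by $1\times\gamma$ and
$\gamma_*\times1$ differ by a lisse sheaf of rank one. This sheaf is trivial on the closed
fibre by the choice of $\gamma$, so it is trivial.

The extension of $\ms F$ by zero is locally acyclic over $S$ away from $\infty$. By proper
base change, the generic stalk of $\Phi_y$ is therefore the first cohomology group of
$\ms F$ on the Milnor fibre at $(y,\infty)$. This group depends only on the henselization
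at that point, and $1\times\gamma$ is an automorphism of the henselization over $S$. We
obtain the required isomorphism. It can be made an isometry by composing it with a square
root of a self-adjoint automorphism.
\end{proof}

\begin{lem}\label{structure}
Let $m\le n$ be admissible, and let $W$ be a representation of $G(V)$ on $S^\circ$. Let
$\ms H$ be one of the sheaves
\[
i_m^*j_*(W\otimes\ms L_\rho),\qquad \mc H^bi_m^!j_*(W\otimes\ms L_\rho),\qquad
\mc H^bi_m^!\big((Rj_*W)|_{Y_n}\big).
\]
In the first two cases $S=Y_n$ and $\rho^{2n}=1$, and in the third $S=X_n$. Then $\ms H$
is lisse on $Y_m^\circ$. If $H^a(Y_m^\circ,\ms H)\ne0$, then $H^{a'}(B_m,U)\ne0$ for some
$a'\le a$ and some irreducible constituent $U$ of the restriction of $W$ to $G(V_{y_0})$.
\end{lem}
\begin{proof}
Write $\ms H=\mathsf T(W)$. The functor $\mathsf T$ is linear and \'etale local. Decompose
$W=\bigoplus_UU\otimes W_U$ under $G(V_y)\times G(\Phi_y)$. On the henselization at
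$y\in B_m(E)$, with $E$ finite, we have
\[
\ms H=\bigoplus_UU(V_y)\otimes\mathsf T(W_U(\Phi_y)).
\]
By Lemma \ref{homog}, the second factors are isomorphic to those at $y_0$. Using the
action of $\Gm$, we see that the geometric germs of $\ms H$ at all closed points are
isomorphic. Since $\ms H$ is generically lisse, it is lisse.

Let $M_U$ be the stalk of $\mathsf T(W_U(\Phi_{y_0}))$ at $y_0$. The same formula shows
that $\ms H$ and $\bigoplus U(V)\otimes M_U$ have equal Frobenius traces on $B_m$. By
Chebotarev's theorem they have the same semisimplification. Each $U(V)$ is pure, hence
geometrically semisimple \cite[3.4.1]{De}. Thus $\ms H|_{B_m}$ is geometrically a
successive extension of direct summands of the $U(V)$. Now apply \eqref{kummer}.
\end{proof}

\begin{lem}\label{fourier}
Let $m<d$ be admissible. On $Y_d$, the complex $i_m^!(V^{\otimes a})$ lies in degrees at
least $(d-m)/2-a$.
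\end{lem}
\begin{proof}
Let $\phi:C^a\to Y_d^\vee$ send $(x_i)$ to the linear form $f\mapsto\sum f(x_i)$. Put
$\ms K=R\phi_!\ms L_{\chi_2(x_1\cdots x_a)}^{\otimes\kappa}$, which lies in $D^{\ge0}$. By
the K\"unneth formula, $(R\pi_!\ms F)^{\otimes a}$ is the unshifted Fourier transform of
$\ms K$. By (F3) it equals $R\mathrm{pr}_{1*}(\mathrm{pr}_2^*\ms K\otimes\ms L_\psi)$.

Restriction with supports commutes with $R\mathrm{pr}_{1*}$. Both $Y_d\times Y_d^\vee$ and
$Y_m^\circ\times Y_d^\vee$ are smooth over $Y_d^\vee$, and $\ms L_\psi$ is lisse. Hence the
restriction with supports of $\mathrm{pr}_2^*\ms K\otimes\ms L_\psi$ lies in degrees at
least $2(\delta(d)-\delta(m))$, and so does its direct image. Since $R\pi_!\ms F$ is
geometrically $V[-1]$ away from the origin, the lemma follows from \eqref{delta}.
\end{proof}

\subsection{Local monodromy}
We use the following theorem of Katz \cite[Chapter 3]{Ka05}. Let $p$ be odd, and let $h$
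vary over all polynomials of a degree $s'\ge10$ prime to $p$. Then the geometric monodromy
group of $H^1_c(\A^1,\ms L_{\psi(h)})$ contains $SL(s'-1)$. Fixing the leading and constant
coefficients of $h$ does not change the identity component of this group, since one can
rescale the variable and twist by a character of order $p$.

\begin{prop}\label{monodromy}
Let $e<d$ be admissible with $r=d-e\ge20$, and let $y$ be a geometric point of
$Y_e^\circ$. Consider the part of the strict henselization of $Y_d$ at $y$ lying over
$Y_d^\circ$. The Zariski closure $H$ of its monodromy on $\Phi=\Phi_y$ contains $G^0(\Phi)$.
\end{prop}
\begin{proof}
Extend scalars to the algebraically closed field $\Omega$ of $y$. By scaling and Lemma
\ref{homog}, we may assume that $y=x^e$.

Let $E\supset\Omega$ be a field, let $R$ be the perfection of $E[[t]]$, and let $K$ be its
fraction field. Let $\lambda$ be a negative even power of $t$. Let $Q\in R[w]$ be even of
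degree $r$, with $Q(0)$ reducing to $1$. Put
\[
F(w)=w^eQ(w),\qquad f(x)=\lambda^eF(x/\lambda)=x^eQ(x/\lambda).
\]
After removing $p$-th powers, $f$ is an $R$-point of $Y_d$ reducing to $y$. So the
absolute Galois group of $K$ acts on $V_f=V_y\perp\Phi$ through $H$, trivially on $V_y$.

Suppose that $w_0\in E^\times$ is a square, that $\varepsilon\ne0$ lies in the maximal
ideal of $R$, and that
\begin{equation}\label{zoom}
\lambda^eF(w_0+\varepsilon v)=c+(b^p-b)+h(v),
\qquad c\in K,\quad b\in K[v],\quad h\in R[v].
\end{equation}
Suppose also that the reduction $\bar h$ has degree prime to $p$. Apply Lemma
\ref{special} in the coordinate $v$, deleting $w_0+\varepsilon v=0$ if $\kappa=1$. Up to a
Tate twist, it shows that $V_f$ contains $H^1_c(\A^1,\ms L_{\psi(\bar h)})$, twisted by the
Artin--Schreier character of $c$. We make two choices of $Q$.

\smallskip\noindent\emph{Step 1: $H$ is irreducible.}
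Put $s=r/2$ and $Q=1+\sum_{i=1}^sQ_iw^{2i}$ with indeterminates $Q_i$. Take
$E=\Omega(Q_1,\dots,Q_s)$ and $\lambda=t^{-2}$. The nonzero critical points of $F$ are the
roots of
\[
e+\sum_{i=1}^s(e+2i)Q_iw^{2i}.
\]
This polynomial is linear in $Q_s$ with coprime coefficients, so it is irreducible. It
involves $w^2$ or $w^4$, so it is separable. Let $w_1,\dots,w_r$ be its roots. We have
$\partial F(w_i)/\partial Q_l=w_i^{e+2l}$. Since $e$ is odd, the cases $l=1,2$ show that
the values $F(w_i)$ are nonzero and distinct.

Over $\overline E$, apply \eqref{zoom} with $w_0=w_i$ and $\varepsilon=t^e$. Then $\bar h$
is quadratic. We find that inertia acts on $\Phi$ by the $r$ distinct Artin--Schreier
characters of $F(w_i)t^{-2e}$. The Galois group of $K$ permutes them as it permutes the
$w_i$, hence transitively. So $H$ is irreducible.

Moreover, \emph{some Galois element fixes one root and negates another}. Indeed, modulo
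$Q_s$ the displayed polynomial is separable of degree $r-2$ or $r-4$, by the argument
above. Inertia at $Q_s=0$ fixes the corresponding roots. It permutes the remaining two or
four roots transitively, since they have valuation $-1/2$ or $-1/4$.

\smallskip\noindent\emph{Step 2: a large special linear subgroup.}
Put $s'=s$ if $p\nmid s$, and $s'=s+1$ otherwise. Let $h_0=\sum_{0<i<s'}c_iv^i$ with
indeterminates $c_i$, and take $E=\Omega(c_i)$. Put $\lambda=t^{-2s'}$,
$\varepsilon=t^{2e}$ and $\beta=(-2)^s$, so that $\lambda^e=\varepsilon^{-s'}$. Determine
$Q$ by the congruence modulo $v^{s+1}$
\[
F(1+\varepsilon v)\equiv
\begin{cases}
\varepsilon^{s'}(h_0+\beta v^s)&\text{if }p\nmid s,\\
\varepsilon^{s'}(h_0+b^p-b),\quad b^p=\beta\varepsilon^{-1}v^s,&\text{if }p\mid s.
\end{cases}
\]
As a polynomial in $w-1=\varepsilon v$, the right side has coefficients in $R$ and reduces
to $\beta(w-1)^s$. Since $w^2-1$ is a local coordinate at $w=1$, there is a unique even
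solution $Q\in R[w]$ of degree at most $r$. It reduces to $(1-w^2)^s$. Thus \eqref{zoom}
holds at $w_0=1$ with $c=0$, and $\bar h$ is $h_0+\beta v^s$ or $h_0+e\beta v^{s+1}$
respectively.

By Katz's theorem, $\Phi$ has a Galois-stable subspace $M$ of dimension $s'-1$ on which
the monodromy contains $SL(M)$. The point $w_0=-1$ gives its dual. Hence
$\Phi=(M\oplus M^\vee)\perp M_0$ with $\dim M_0\le2$. The Lie algebra $\mf h$ of $H$
contains $\mf{sl}(M)$, acting trivially on $M_0$.

\smallskip\noindent\emph{Step 3: $\mf h$ is irreducible.}
By Clifford's theorem, $\Phi$ is a sum of irreducible $\mf h$-modules of equal dimension.
This dimension is at least $s-1>r/3$. Suppose that there are two summands. Then one
contains $M$ and the other contains $M^\vee$, so they are nonisomorphic, isotropic, and
permuted by $H$. The inertia group of Step 1 acts through a group of odd order and
preserves both. Each summand therefore contains exactly one character from each pair
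$\pm w_i$. The element found in Step 1 can neither preserve nor exchange the summands,
which is a contradiction.

\smallskip\noindent\emph{Step 4: conclusion.}
Write $\mf g(\cdot)$ for the Lie algebra of $G(\cdot)$. Put $\Sigma=\mathrm{Sym}^2M$ if
$\kappa=0$ and $\Sigma=\wedge^2M$ if $\kappa=1$. Then
\[
\mf g(\Phi)=\mf{gl}(M)\oplus\mf g(M_0)\oplus(M\otimes M_0)\oplus(M^\vee\otimes M_0)
\oplus\Sigma\oplus\Sigma^\vee.
\]
The algebra $\mf h$ is the sum of its $\mf{sl}(M)$-isotypic parts. Write
$\mf h\cap(M^\vee\otimes M_0)=M^\vee\otimes M_1$. If $\Sigma^\vee\not\subset\mf h$, taking
brackets shows that $M_1$ is isotropic. Then $M\oplus M_1$ is $\mf h$-stable, contrary to
Step 3. So $\mf h$ contains $\Sigma^\vee$, and likewise $\Sigma$, and hence
$\mf g(M\oplus M^\vee)$. Now $M\oplus M^\vee\oplus M_1$ is $\mf h$-stable. Therefore
$M_1=M_0$ and $\mf h=\mf g(\Phi)$.
\end{proof}

\section{A vanishing theorem}

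\begin{thm}\label{vanishing}
Let $S$ be $X_n$, or $Y_n$ with $n$ admissible. Let $W$ be an irreducible representation
of $G(V)$ of width at most $k$. If $H^i(S^\circ,W)\ne0$, then
\[
\dep W\le96ki+25.
\]
\end{thm}

We estimate local cohomology in \S\ref{s41}, treat $Y_n$ in \S\ref{s42}, and pass to $X_n$
in \S\ref{s43}. Throughout, $W$ is irreducible of width at most $k$.

\subsection{Local cohomology along a stratum}\label{s41}

\begin{prop}\label{costalk}
Let $m<d$ be admissible, let $\rho^{2d}=1$, and put $\ms G=j_*(W\otimes\ms L_\rho)$ on
$Y_d$. If $\mc H^bi_m^!\ms G\ne0$, then $b\ge2$ and $d-m\le96k(b-1)$.
\end{prop}
\begin{proof}
The sheaf $\ms G$ is the direct image of its restriction to $Y_d\setminus Y_m$, so
$b\ge2$. We may therefore assume that $r=d-m>96k$. We work on the strict henselization at
a closed point $y\in Y_m^\circ$. As usual, (F1) is applied there by reducing modulo powers
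of $\ell$ and descending to \'etale neighbourhoods.

Call a stratum $Y_e^\circ$ \emph{deep} if $e-m\le r/(8k)$. Call a sheaf \emph{negligible}
if it is lisse on each stratum and zero on the deep ones. Such a sheaf is filtered by
extensions by zero from the other strata. By (F1) and \eqref{delta}, its image under
$i_m^!$ lies in degrees greater than $r/(32k)$.

Near $y$, the sheaf $\ms G$ is a direct sum of sheaves
$\ms G'=j_*(U'(\Phi_y)\otimes\ms L_\rho)$ with $U'$ irreducible of width at most $k$. These
are lisse on each stratum by Lemma \ref{structure}. Suppose that $\ms G'$ is not
negligible, so that it has a nonzero stalk at a point $y'$ of a deep stratum. The space
$\Phi_{y'}$ is nondegenerate of codimension at most $r/(8k)$ in $\Phi_y$. By Proposition
\ref{monodromy}, every open subgroup of the local monodromy at $y'$ has Zariski closure
between $G^0(\Phi_{y'})$ and $G(\Phi_{y'})$. Hence $\dep U'\le r/(8k)$. By (R2),
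$U'(\Phi_y)\otimes\ms L_\rho$ is a summand of $\Phi_y^{\otimes a}\otimes\Lambda$, where
$a\le r/8$ and $\Lambda$ has rank one and finite order.

Since $a<\dim\Phi_{y'}$, the groups $G^0(\Phi_{y'})$ and $G(\Phi_{y'})$ have the same
invariants in $\Phi_y^{\otimes a}$. The stalk at $y'$ is nonzero, so $\Lambda$ is trivial
on the local monodromy there. It is then unramified along the divisor $a_d=0$, and hence
trivial by purity of the branch locus. Thus $\ms G'$ is a summand of $j_*j^*V^{\otimes a}$.

For each partial matching of $\{1,\dots,a\}$, with $l$ pairs say, insert the invariant
tensor of $j^*V^{\otimes2}$ in the matched positions. This defines
\[
\theta:\bigoplus_{\text{partial matchings}}V^{\otimes(a-2l)}\longrightarrow
j_*j^*V^{\otimes a}.
\]
At any point $y'$ of a deep stratum, the stalk of the target is the space of
$G(\Phi_{y'})$-invariants in $(V_{y'}\perp\Phi_{y'})^{\otimes a}$. We have
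$a<\dim\Phi_{y'}$. By the two fundamental theorems of invariant theory \cite{We}, this
space is therefore the direct sum of the spaces $V_{y'}^{\otimes(a-2l)}$ with the
invariant tensor of $\Phi_{y'}$ inserted. The invariant tensor of $V$ is the sum of those
of $V_{y'}$ and $\Phi_{y'}$. So $\theta_{y'}$ is unitriangular, and in particular bijective.

The kernel and cokernel of $\theta$ are thus negligible. By Lemma \ref{fourier}, $i_m^!$
of its source lies in degrees at least $3r/8$. We conclude that $b+1>r/(32k)$. Since
$b\ge2$, this gives $r<32k(b+1)\le96k(b-1)$.
\end{proof}

\subsection{Characters of order $p$}\label{s42}

\begin{prop}\label{monic}
If $d$ is admissible and $H^i(B_d,W)\ne0$, then $\dep W\le96ki+23$.
\end{prop}
\begin{proof}
We use induction on $d$. We may assume that $\dep W>23$, and we note that $\dep W\le d$.
By \eqref{kummer}, $H^i(Y_d^\circ,W\otimes\ms L_\rho)\ne0$ for some $\rho$. Put
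$\ms G=j_*(W\otimes\ms L_\rho)$.

If $\ms G$ is nonzero on $Y_e^\circ$ with $1\le e\le d-20$, then $\dep W\le e$ by
Proposition \ref{monodromy}. Hence $\ms G$ vanishes on $Y_e^\circ$ whenever
$1\le e<\dep W-19$. In particular it vanishes on $Y_1^\circ$. Its specialization maps are
injective, so it also vanishes at the origin. By (F2), $H^*(Y_d,\ms G)=0$. It follows that
\[
H^{i+1}(Y_m^\circ,i_m^!\ms G)\ne0\quad\text{for some }m<d.
\]

If $m=0$, then (F1) and \eqref{delta} give $i+1\ge(\dep W-19)/4$, which suffices.

If $m\ge1$, then $H^a(Y_m^\circ,\mc H^bi_m^!\ms G)\ne0$ for some $a,b$ with $a+b=i+1$.
Lemma \ref{structure} supplies a constituent $U$ with $H^{a'}(B_m,U)\ne0$ and $a'\le a$. By
(R1), the induction hypothesis and Proposition \ref{costalk},
\[
\dep W\le\dep U+(d-m)\le96ka+23+96k(b-1)=96ki+23.\qedhere
\]
\end{proof}

By \eqref{kummer}, this proves Theorem \ref{vanishing} for $S=Y_n$.

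\subsection{All super-even characters}\label{s43}
Let $S=X_n$ and $\ms K=(Rj_*W)|_{Y_n}$. Applying (F2) on both $X_n$ and $Y_n$, we get
\[
H^i(X_n^\circ,W)=(R^ij_*W)_0=H^i(Y_n,\ms K).
\]
The subspace $Y_n$ is cut out by $\dim X_n-\delta(n)$ equations. By (F1) we have
$\ms K[\delta(n)]\in{}^pD^{\ge0}$, so $i_m^!\ms K$ lies in degrees at least
$\delta(n)-\delta(m)$. One of $n$ and $n-2$ is admissible, so this number is at least
$(n-m-2)/4$.

Suppose that $H^i(X_n^\circ,W)\ne0$. Then $H^a(Y_m^\circ,\mc H^bi_m^!\ms K)\ne0$ for some
$m,a,b$ with $a+b=i$ and $n-m\le4b+2$. If $m=0$, then $\dep W\le n\le4i+2$. Otherwise
Lemma \ref{structure}, Proposition \ref{monic} and (R1) give
\[
\dep W\le96ka+23+4b+2\le96ki+25.
\]
This completes the proof of Theorem \ref{vanishing}.\qed

\section{Proof of Theorem \ref{main}}
Write $\langle\cdot\rangle$ for the average over $\mc F_g$. Put
$c_\mu=c_\mu(\Theta_\chi)$ and $\sigma=\det(-\Theta_\chi)$. Let $S$ be the parameter
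space of the family, and put $h=\dim S$, so that $\#\mc F_g=q^h-q^{h-1}$. Implied constants
may depend on $q$ and $k$.

The family is the difference of two groups of characters, of moduli $T^{m+1}$ with $m=n$
and $m=n-2$. Such a group is trivial on $F=f^*$ exactly when
\begin{equation}\label{orth}
\begin{cases}
F(T)\equiv F(-T)\pmod{T^{m+1}}&\text{for }\mc S_g,\\
F'(T)F(-T)+F(T)F'(-T)\equiv0\pmod{T^m}&\text{for }\mc A_g.
\end{cases}
\end{equation}
Indeed, the second condition says that the power sums of the roots of $f$ vanish in all
odd degrees up to $m$.

\subsection{The main term: small partitions}

\begin{prop}\label{small}
If $|\mu|\le g$, then $\langle c_\mu\rangle=A_\mu$. If moreover $\kappa=1$, then
$\langle\sigma c_\mu\rangle=0$.
\end{prop}
\begin{proof}
Let $\deg f\le g$. For both values of $m$, the congruences \eqref{orth} are then
equalities, by comparison of degrees. So $\langle\chi(f^*)\rangle$ is $1$ if $f$ is
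diagonal and $0$ otherwise. Hence $\langle\prod\mc L(u_i,\chi)\rangle$ and $Z(u)$ agree up
to total degree $g$. The first assertion follows from Lemma \ref{expansion}.

Let $\kappa=1$. The sheaf $\det V$ has order at most $2$ on
$S^\circ\cong\Gm\times\A^{h-1}$, so $\sigma$ is a constant times a power of $\chi_2(a_n)$.
The substitution $x\mapsto sx$ multiplies $\Theta_\chi$ by $\chi_2(s)$, and $N$ is odd.
Hence $\sigma$ is a constant times $\chi_2(a_n)$. The characters with a given $a_n$ form a
coset of the imprimitive subgroup. For $\deg f\le g$, the mean of $\chi(f^*)$ on this coset
is again $1$ or $0$ according as $f$ is diagonal or not. Summing over $a_n$ gives
$\langle\sigma\chi(f^*)\rangle=0$, and the second assertion follows.
\end{proof}

\subsection{The error term: large partitions}

\begin{prop}\label{large}
If $\mu_1\le g<|\mu|$, then
\[
|\langle c_\mu\rangle|+|\langle\sigma c_\mu\rangle|\ll(8k+9)^{3kg}q^{-g/(192k^2)}.
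\]
\end{prop}
\begin{proof}
Up to sign, $c_\mu$ and $\sigma c_\mu$ are the characters of $W_\mu$ and
$W_\mu\otimes\det$. Let $W$ be either representation, and let $M_e$ be the sum of its
Frobenius traces over $S^\circ(\bF_{q^e})$. It is self-dual, has width at most $k$, and has
depth at least $\mu_1>g/k$. By Theorem \ref{vanishing}, $H^i(S^\circ,W)=0$ for
$i<i_0:=g/(96k^2)-1$. Poincar\'e duality, the trace formula and Deligne's theorem
\cite[3.3.1]{De} give
\begin{equation}\label{growth}
\limsup_{e\to\infty}|M_e|^{1/e}\le q^{h-i_0/2}.
\end{equation}

By Lemma \ref{expansion} and \eqref{alt}, both $c_\mu$ and $\sigma c_\mu$ are, up to sign,
coefficients of $D\Delta\prod\mc L(u_i,\chi)$. Each is thus a signed sum of at most
$2^{k^2}$ coefficients of $\prod\mc L(u_i,\chi)$. Sum one such coefficient over the family
over $\bF_{q^e}$, using orthogonality. Apart from factors of the form $\alpha^e$, the result
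is a difference of two sums of $\omega(f_1\cdots f_k)$. These run over monic $f_i$ of fixed
degrees at most $N$ whose product satisfies \eqref{orth}.

This condition consists of at most $g+1$ equations of degree at most $2k$, in at most $kN$
variables. If $\kappa=1$, one more variable and one more equation express the sum of
$\omega$ as a difference of point counts. Bombieri \cite{Bo} proved that the zeta function
of a variety in $\A^v$ defined by $r$ equations of degree at most $d$ has at most
$(4d+9)^{v+r}$ zeros and poles. Consequently
\[
M_e=\sum_{l=1}^{B}\pm\beta_l^e\quad(e\ge1),\qquad B\ll(8k+9)^{(2k+1)g}\le(8k+9)^{3kg}.
\]
After cancelling equal terms, \eqref{growth} forces $|\beta_l|\le q^{h-i_0/2}$ for every
$l$. Take $e=1$ and divide by $q^h-q^{h-1}$.
\end{proof}

\subsection{Completion of the proofs}
Put $R_\mu^+=R_\mu(u;1)$ and $R_\mu^-=0$ if $\kappa=0$. Put
$R_\mu^\pm=\frac12(R_\mu(u;1)\pm R_\mu(u;-1))$ if $\kappa=1$. By Lemma \ref{expansion},
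\[
\Big\langle\prod_{i=1}^k\mc L(u_i,\chi)\Big\rangle
=\sum_{\mu_1\le g}\big(\langle c_\mu\rangle R_\mu^++\langle\sigma c_\mu\rangle R_\mu^-\big).
\]
By Lemma \ref{euler}, the main term of Theorem \ref{main} is $\sum_\mu A_\mu R_\mu^+$. By
\eqref{Rbound}, this series converges uniformly for $|u_i|=1$. The terms with $|\mu|\le g$
in the two sums agree, by Proposition \ref{small}. There are at most $(g+1)^k$ partitions
with $\mu_1\le g$. Proposition \ref{large}, Lemma \ref{euler} and \eqref{Rbound} therefore
bound the difference by
\[
\ll g^{k^2+k}\Big((8k+9)^{3kg}q^{-g/(192k^2)}+q^{-g/8}\Big).
\]
The assumption on $q$ gives $(8k+9)^{3kg}\le q^{g/(400k^2)}$. Since
$\frac1{192}>\frac2{400}$, Theorem \ref{main} follows.

At $u=(1,\dots,1)$, Weyl's dimension formula for $Sp(2k)$ or $Spin(2k)$ gives
\[
R_\mu^+=s_\mu(1,\dots,1)\prod_{(i,j)\in I}\frac{N-\mu_i-\mu_j+i+j-2\kappa}{i+j-2\kappa}.
\]
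Multiplying by $A_\mu$ and summing over $\mu$, we obtain a polynomial in $N$ of degree
$\#I$ with the stated leading coefficient. This proves Corollary \ref{central}.\qed

\end{document}
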